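\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\newcommand{\Tk}{T_{\mathrm{kin}}}
\newcommand{\nin}{n_{\mathrm{in}}}
\title[Wave kinetic theory almost up to the kinetic time]{One-dimensional wave kinetic theory almost up to the kinetic time}
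\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the one-dimensional MMT (Majda, McLaughlin, and Tabak) model with dispersion relation $|k|^\sigma$, $0<\sigma\le2$, $\sigma\ne1$, and cubic nonlinearity of size $\alpha=L^{-\gamma}$ on a torus of length $L$. Existing derivations of one-dimensional wave kinetic equations stop at $\Tk^{2/3}$, where $\Tk\sim\alpha^{-2}$, and individual Feynman diagrams diverge after that time. We show that these divergences cancel, and justify the kinetic equation up to $L^{-\epsilon}\Tk$. This holds for every $0<\gamma<1$ for the cubic NLS, for $\gamma\le\frac12$ if $1<\sigma<2$, and for $\gamma\le\frac1{3-\sigma}$ if $0<\sigma<1$. In the last case the collision kernel is nontrivial, and the spectrum agrees with the kinetic equation to every order in $t/\Tk$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
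Wave kinetic theory predicts that the spectrum of a weakly nonlinear random wave field in a large box obeys a closed equation, the \emph{wave kinetic equation} (WKE). If the nonlinearity has strength $\alpha$, this equation acts on the timescale
\[
\Tk=\frac1{2\alpha^2}.
\]
For the cubic Schr\"odinger equation (NLS) in dimension $d\ge3$ the prediction is a theorem. In dimension one, rigorous results have stayed a fixed power of $\Tk$ away from this timescale. We remove that power loss for the MMT model
\begin{equation}\label{MMT}
\big(i\partial_t-(2\pi)^{1-\sigma}|\nabla|^\sigma\big)u+\alpha|u|^2u=0,\qquad u(0)=u_{\mathrm{in}},\qquad x\in\mathbb T_L=\R/L\Z,
\end{equation}
where $0<\sigma\le2$ and $\sigma\ne1$. The case $\sigma=2$ is the NLS.

\subsection{Statement of the main result}
We work in the setting of Vassilev \cite{V}. Write $u=L^{-1/2}\sum_{k\in\Z_L}\widehat u(k)e^{2\pi ikx}$, where $\Z_L=L^{-1}\Z$, and take
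\begin{equation}\label{DAT}\tag{DAT}
\widehat{u_{\mathrm{in}}}(k)=\sqrt{\nin(k)}\,g_k .
\end{equation}
Here $\nin\ge0$ is a Schwartz function, and the $g_k$ are i.i.d., either standard complex Gaussian or uniform on the unit circle. A \emph{quartet} is a tuple with $k_1-k_2+k_3-k_4=0$. For $\phi_j=\phi(k_j)$ put
\begin{equation}\label{W}
\W[\phi]=\phi_1\phi_2(\phi_3-\phi_4)+\phi_3\phi_4(\phi_1-\phi_2).
\end{equation}
The kinetic equation is
\begin{equation}\label{WKE}\tag{WKE}
\partial_sn=\K(n),\qquad
\K(\phi)(k_4)=\int_{\R^2}\W[\phi]\,\delta\big(|k_1|^\sigma-|k_2|^\sigma+|k_3|^\sigma-|k_4|^\sigma\big)\,dk_1dk_3 .
\end{equation}
For $\sigma>1$ one has $\K=0$. In the theorems below we fix $\nin$, $\gamma\in(0,1)$, $A>0$ and a small $\epsilon>0$. We set $\alpha=L^{-\gamma}$ and take $L$ large.

\begin{theorem}[NLS]\label{thm-nls}
Let $\sigma=2$ and $T=L^{2\gamma-\epsilon}$. There is $\delta>0$ such that, uniformly in $k\in\Z_L$ and $L^\epsilon\le t\le T$,
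\[
\E|\widehat u(t,k)|^2=\nin(k)+O\Big(L^{-\delta}\frac t{\Tk}\Big).
\]
\end{theorem}

\begin{theorem}[MMT]\label{thm-mmt}
Let $0<\sigma<2$, $\sigma\ne1$, and
\begin{equation}\label{T}
T=L^{-\epsilon}\min(L^{2\gamma},L^\kappa),\qquad
\kappa=\begin{cases}\frac2{3-\sigma},&0<\sigma<1,\\ 1,&1<\sigma<2.\end{cases}
\end{equation}
With probability at least $1-L^{-A}$, equation \eqref{MMT} has a smooth solution on $[0,T]$. Let expectations be restricted to the event that it does. There is $\delta>0$ such that, uniformly in $k\in\Z_L$ and $L^\epsilon\le t\le T$,
\begin{equation}\label{main}
\E|\widehat u(t,k)|^2=\nin(k)+\frac t{\Tk}\K(\nin)(k)+O\Big(L^{-\delta}\frac t{\Tk}\Big).
\end{equation}
If $0<\sigma<1$, the same conclusions also hold with $T=L^{-\epsilon}\min(L^{3\gamma/2},L)$.
\end{theorem}

\begin{theorem}[All orders]\label{thm-all}
Let $0<\sigma<1$ and let $T$ be given by \eqref{T}. Let $\sum_ls^l\nu_l(k)$ be the formal power series solution of \eqref{WKE} with $\nu_0=\nin$. For every $M\ge1$ and $\delta>0$, and for $L^\epsilon\le t\le T$,
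\[
\frac1L\sum_{k\in\Z_L}\Big|\E|\widehat u(t,k)|^2-\sum_{l=0}^M\Big(\frac t{\Tk}\Big)^l\nu_l(k)\Big|
\lesssim\Big(\frac t{\Tk}\Big)^{M+1}+L^\delta\,t^{-\frac{1-\sigma}2}\frac t{\Tk}.
\]
\end{theorem}

We add some comments.
\begin{itemize}
\item Theorems 1.1 and 1.2 of \cite{V} are the first two statements with $L^{5\gamma/4}$ in place of $L^{2\gamma}$, and with the smaller exponent $\frac1{2-\sigma}$ in place of $\frac2{3-\sigma}$.
\item The power of $\Tk$ in \eqref{T} is optimal whenever $\K(\nin)$ is nontrivial. Indeed, this function has integral zero, so the right side of \eqref{main} takes negative values once $t\gg\Tk$.
\item We do not reach $t=c\,\Tk$. Quartets with four nearly equal wave numbers give the first Duhamel iterate a variance of order $\alpha^2t\log t$, so that endpoint requires a resummation which we do not perform. We also do not claim that the finite-size restriction $T\ll L^\kappa$ is optimal.
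\end{itemize}

\subsection{Background literature}
\subsubsection{Rigorous derivations}
After the work of Lukkarinen--Spohn \cite{LS} at equilibrium, the WKE for the NLS in higher dimensions was justified on subkinetic timescales in \cite{BGHS,CG,DH1}. Deng--Hani then reached the kinetic time and beyond \cite{DH2,DH3,DH4}.

\subsubsection{1D results}
The model was introduced in \cite{MMT}. Vassilev \cite{V} gave the first derivation, up to $\Tk^{5/8}$, and Wu \cite{Wu} treated a reduced $\beta$-FPUT chain. Deng--Ionescu--Pusateri \cite{DIP} propagated randomness for gravity water waves up to $\Tk^{2/3}$, and noted that their analysis applies to \eqref{MMT}. The exponent $2/3$ was then reached by Vassilev--Wu \cite{VW} for the full $\beta$-FPUT chain and by L\"u \cite{Lu} for the quasilinear MMT model. The paper \cite{DIP} also exhibits diagrams, called broken chains, which diverge after $\Tk^{2/3}$, and leaves open whether they cancel. Proposition \ref{prop-main} shows that for \eqref{MMT} no such divergence survives in the sum of all diagrams of a given order. Integrability is not used.

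\subsubsection{Sources of the method}
Molecules, the cutting of atoms, and counting by removing bridges and atoms come from \cite{DH2,DH3} and their one-dimensional versions \cite{V,DIP}. Time-dependent Wick polynomials were used in kinetic theory by Lukkarinen--Marcozzi \cite{LM}. Our cancellation extends that of irregular chains in \cite{DH2}, and resembles the cancellation of closed loops in the Tomonaga model \cite{DL}. Grouping a graph into clusters by scale is standard in renormalization theory \cite{GN}. A normal form for the high frequencies of the remainder, similar to the one in Section \ref{sec-lin}, appears in \cite{Lu}.

\subsection{High-level proof overview}
\begin{itemize}
\item The \textbf{counting estimates} (Section \ref{sec-count}) lose only at \emph{soft} interactions, which transfer a wave number $\lesssim T^{-1/2}$.
\item We \textbf{Wick order} the expansion around a spectrum that solves a mollified WKE (Sections \ref{sec-ref} and \ref{sec-wick}). The cancellations then appear as differences in the coefficients of single atoms.
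\item We cut the soft atoms scale by scale. Only \textbf{deficient clusters}, which influence the future through a single soft atom, can cause a loss (Section \ref{sec-red}).
\item Each minimal deficient cluster has a \textbf{compensating gain} (Section \ref{sec-stage2}). Either counting provides it, or the cluster contains two atoms joined by four disjoint subgraphs. In the second case we integrate by parts: in time if $\sigma>1$, and along a scaling vector field if $\sigma<1$.
\item The \textbf{remainder} is controlled through the symplectic structure of the linearized flow, with no further diagrams (Section \ref{sec-lin}).
\end{itemize}

\section{Preparations}
\subsection{Preliminary reductions}
Let $\omega(k)=2\pi|k|^\sigma$. For a quartet put
\[
q=k_1-k_2,\quad p=k_3-k_2,\quad \Omega=\omega(k_1)-\omega(k_2)+\omega(k_3)-\omega(k_4),\quad \e=1-\one_{p=0}-\one_{q=0}.
\]
By conservation of mass, $V=\exp(-2i\alpha t\fint|u|^2)\,u$ solves
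\begin{equation}\label{gauged}
\partial_tV=-i\omega(D)V+i\alpha\mathcal N(V),\qquad \mathcal N(V)=\Big(|V|^2-2\fint|V|^2\Big)V.
\end{equation}
The coefficients $a_k=e^{it\omega(k)}\widehat V(t,k)$ satisfy $|a_k|=|\widehat u(t,k)|$ and
\begin{equation}\label{eq-a}
\partial_ta_{k_4}=\frac{i\alpha}L\sum_{k_1,k_3}\e\,e^{-it\Omega}a_{k_1}\overline{a_{k_2}}a_{k_3}.
\end{equation}
Let $\J_r(t,k)$ be the term of order $r$ in $\alpha$ of the formal solution of \eqref{eq-a}. For any other formal series $f$, we write $f^{(r)}$ for its term of order $r$. Both include the factor $\alpha^r$.

\subsection{Parameters, notations, and norms}
Fix $N\ge10^4/\epsilon$. All orders below are at most $2N$, and constants may depend on $N$. Let $K=L^\theta$, where $\theta>0$ is chosen last. We write $X\la Y$ if $|X|\le C_\theta K^CY$ with $C$ independent of $\theta$. This absorbs logarithms of $L$. An error is \emph{negligible} if it can be made smaller than any prescribed power of $L$.

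Put $\kappa=2$ if $\sigma=2$. Through Section \ref{sec-stage2}, $T$ is any number with $L^\epsilon\le T\le L^{\kappa-\epsilon}$, and
\[
S=T^{1/2},\qquad S_*=\min(S,L/S),\qquad \lambda=\alpha S.
\]
Thus $S\le L$, the case $T>L$ occurs only for $\sigma=2$, and
\begin{equation}\label{poisson}
TS^{1-\sigma}\le L^{1-\epsilon}\qquad\text{if }\sigma<1.
\end{equation}
Let $0\le\varphi\le1$ be smooth, even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. We write $\|f\|_1=L^{-1}\sum_k|f(k)|$. The norm $\|f\|_{BV}$ is the supremum plus the total variation. The \emph{volume} of a set of lattice configurations with $d$ free wave numbers is $L^{-d}$ times its cardinality. Volumes with a weight are defined in the same way.

\subsection{The main estimates}
We call data \emph{admissible} if the $a_k(0)$ are independent and rotation invariant, their moments of each order are uniformly bounded, and $\E|a_k(0)|^2=n_0(k)$. Here $n_0$ must be smooth, with bounded derivatives, and supported in $|k|\la1$. The main example is the \emph{truncated datum} $\varphi(k/K)\widehat{u_{\mathrm{in}}}(k)$.

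\begin{proposition}[Bound on iterates]\label{prop-main}
For admissible data, $r_1,r_2\le N$ and $0\le t\le T$,
\[
\big|\E\,\J_{r_1}(t,k)\overline{\J_{r_2}(t,k)}\big|\la\lambda^{r_1+r_2}.
\]
\end{proposition}

\begin{proposition}\label{prop-l1}
Let $\sigma<1$ and let $n(t,k)$ be the reference spectrum of Definition \ref{def-ref}. For admissible data, $1\le r\le N$ and $0\le t\le T$,
\[
\Big\|\sum_{r_1+r_2=r}\E\,\J_{r_1}(t)\overline{\J_{r_2}(t)}-n^{(r)}(t)\Big\|_1\la\lambda^rS^{-1}.
\]
\end{proposition}

\subsection{Hard and soft interactions}
Let $2^{J-1}<S\le2^J$. Write $\varphi(Sq)\one_{q\ne0}=\sum_{j=1}^J\e_j(q)$, where $\e_j$ is the restriction to $2^{1-j}<S|q|\le2^{2-j}$ for $j<J$, and to $0<S|q|\le2^{2-J}$ for $j=J$. Then
\begin{equation}\label{symbols}
\e=\big[1-\varphi(Sp)-\varphi(Sq)\big]+\sum_{j=1}^J\e_j(q)+\sum_{j=1}^J\e_j(p).
\end{equation}
The bracket is the \emph{hard} symbol and has \emph{level} $0$. On its support, either $|p|,|q|\ge1/S$ or $|p|,|q|\le2/S$. The symbols $\e_j$ are \emph{soft} and have level $j$. For $\e_j(q)$ we call $q$ the \emph{transfer} and the pairs $\{1,2\}$, $\{3,4\}$ the \emph{halves}. For $\e_j(p)$ we exchange the labels $1$ and $3$. Since a transfer is a nonzero element of $\Z_L$, the set of transfers of level $j$ has volume $\lesssim2^{-j}/S$. It is empty unless $2^j\lesssim L/S$.

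\section{Counting estimates}\label{sec-count}
In this section all wave numbers are $\la1$. A \emph{constraint} is a condition $|\Omega-\beta|\le1/T$, and all bounds are uniform in $\beta$. Put $\Delta_{ij}=|\omega'(k_i)-\omega'(k_j)|$, with the value $\infty$ if $\sigma<1$ and $k_ik_j=0$. Note that $|k_i-k_j|\la\Delta_{ij}$.

\begin{lemma}\label{lem-vc}
Consider quartets satisfying a constraint.
\begin{enumerate}[(a)]
\item If all wave numbers except $k_i,k_j$ are fixed, the set where $\Delta_{ij}\ge\rho$ has volume $\lesssim(T\rho)^{-1}+L^{-1}$.
\item (Two-vector counting.) On the support of a symbol in \eqref{symbols}, the volume with two wave numbers fixed is $\la1/S$. The only exception is when the symbol is soft of level $j$ and the unknown pair is a half. Then the volume is $\la2^j/S$.
\item (Three-vector counting.) With one wave number fixed, the volume is $\la1/T$. If $T>L$, we assume here that $pq\ne0$, or that the quartet lies in the support of a symbol in \eqref{symbols}.
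\end{enumerate}
If $T\le L$, the wave numbers may range over arbitrary translates of $\Z_L$. By averaging over translates, sums may then be replaced by integrals.
\end{lemma}
\begin{proof}
(a) There is one free variable, and the derivative of $\Omega$ in it has modulus $\Delta_{ij}$. The function $\omega''$ is a constant multiple of $|k|^{\sigma-2}$. So the line splits into $O(1)$ points and intervals on which this derivative is monotone and does not change sign.

(b) The set where $|k_i-k_j|\ge1/S$ has volume $\la1/S$ by (a). If $i$ and $j$ have the same parity, the complement is an interval of length $O(1/S)$. Otherwise one of $p,q$ is known and equals $\pm(k_i-k_j)$, and the other is the free variable. For the hard symbol, if the known one is less than $1/S$ in modulus, the free one is $O(1/S)$. For a soft symbol the free variable is $O(1/S)$ unless the pair is a half. For a half, use (a) if the level is less than $J$, and the trivial bound if it is $J$.

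(c) By symmetry, fix $k_4$. If $T\le L$, fix $q$ and apply (a) to $k_1,k_2$. The volume is $\la L^{-1}\sum_q\min(1,(T|q|)^{-1}+L^{-1})\la1/T$. If $T>L$, then $\Omega=-4\pi pq$, so the integer $L^2pq$ takes $O(L^2/T)$ values. The divisor bound handles $pq\ne0$. The permitted points with $pq=0$ have $|p|,|q|\le2/S$, so their volume is $\lesssim(SL)^{-1}\le1/T$.
\end{proof}

\begin{definition}
A \emph{counting graph} $G$ is a connected graph whose vertices, called \emph{atoms}, have four legs labelled $1,\dots,4$. Each \emph{bond} joins an odd leg to an even leg. Loops, multiple bonds, and a circle without atoms are allowed. Each atom $x$ has a constraint and a symbol from \eqref{symbols}, of level $j(x)$.

A \emph{decoration} assigns to each atom a quartet that lies in the support of its symbol and satisfies its constraint. The wave numbers at the two ends of each bond must differ by a prescribed shift. If there are $h$ atoms, there are $h+1$ free wave numbers. The \emph{size} of $G$ is $S^h$ times the volume of its decorations, and we put $H(G)=\prod_x2^{j(x)}$.

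To \emph{split} a soft atom is to replace it by its two halves, regarded as points of degree two. A \emph{figure eight} at $v$ is a pair of cycles that meet only at $v$.
\end{definition}

\begin{proposition}\label{prop-count}
Let $G$ be a counting graph.
\begin{enumerate}[(a)]
\item With any one bond fixed, the size is $\la H(G)$.
\item If in addition one constraint is dropped, the size is $\la SH(G)$.
\item Suppose there is a figure eight at a hard atom $v$, and let $i,j$ be the legs of $v$ on one of its cycles. With the weight $\min(1,\Delta_{ij})$, the size is $\la H(G)/S_*$.
\item Suppose that cutting two given bonds leaves $G$ connected, and require their wave numbers to agree up to a prescribed shift. Then the size is $\la H(G)/S_*$.
\end{enumerate}
The bounds (c) and (d) hold with a suitable bond fixed, hence also with none fixed. In both, the factor $2^{j(e)}$ may be omitted for one soft atom $e$ whose splitting leaves $G$ connected.
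\end{proposition}
\begin{proof}
(a) Consider the graph of bonds whose wave numbers are still unknown. Degrees refer to this graph, and $\chi$ is its cycle rank. Since $G$ has even degrees, it has no bridges, so initially $\chi=h$. A bridge of the unknown graph is determined by summing the quartet relations on one side of it. We delete bridges as soon as they appear.

Every remaining component with a bond has an atom of degree $2$ or $3$. We remove such an atom by counting its unknown legs. In degree $3$ this lowers $\chi$ by $2$ and costs $S^{-2}$. In degree $2$ it lowers $\chi$ by $1$ and costs at most $2^{j(x)}/S$. This proves (a).

(b) If the atom without a constraint has degree $3$, its component contains another atom of odd degree, and we remove that one instead. If it is removed in degree $2$, the trivial bound loses at most $S$.

(c) Let $C_2$ be the cycle through the legs $i,j$, and $C_1$ the other cycle. Fix a bond of $C_1$ and remove the atoms of $C_1\setminus\{v\}$ consecutively, moving away from that bond. Each has degree at most $3$ at its turn. The cycle $C_2$ is untouched, so $v$ now has exactly the unknown legs $i,j$. By Lemma \ref{lem-vc}(a) and a dyadic decomposition of $\Delta_{ij}$, removing $v$ costs $\la T^{-1}+L^{-1}\lesssim(SS_*)^{-1}$. Finish as in (a).

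(d) Fix one of the two bonds. The other is then determined although it is not a bridge. This lowers $\chi$ by $1$ and costs $1/L\le(SS_*)^{-1}$.

For the last assertion, postpone the removal of $e$ as long as possible. If it is forced, $e$ is the only atom of degree less than $4$ in its component, so it has degree $2$. The rest of that component is attached to $G$ only through these two legs. They cannot form a half, because splitting $e$ would then disconnect $G$. So the cost is $1/S$.

This applies unless we are in (c) and $e\in C_1$. In that case start from a bond of $C_1$ at $e$ and remove $e$ first. If $e$ has degree $2$ at that moment, detaching its two known legs disconnects $G$. Again they do not form a half, so neither does the unknown pair.
\end{proof}

The next lemma converts time integrals into constraints.

\begin{lemma}\label{lem-time}
Let $\mathbf k$ range over $L^{O(1)}$ points, and let $\Omega_1(\mathbf k),\dots,\Omega_d(\mathbf k)$ be real and $\la1$. Let $F(\mathbf t,\mathbf k)$ be a product of $O(1)$ factors $f_i$. Suppose each $f_i$ depends on $\mathbf t$ through one variable $t_x$ or $t_x-t_y$, with $BV$ norm at most $\rho_i(\mathbf k)$. Then
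\[
\sum_{\mathbf k}\Big|\int_{[0,T]^d}Fe^{-i\sum t_x\Omega_x}\,d\mathbf t\Big|\la T^d\sup_{\beta\in\R^d}\sum_{\mathbf k}\prod_i\rho_i\prod_x\one_{|\Omega_x-\beta_x|\le1/T}.
\]
\end{lemma}
\begin{proof}
Include the functions $\one_{[0,T]}(t_x)$ among the $f_i$ and insert $\prod_x\varphi(t_x/T)$. Expand each $f_i$ in a Fourier series of period $10T$. The $l$th coefficient is $O(\rho_i/\langle l\rangle)$ and the partial sums are $O(\rho_i)$. By Parseval's identity we may truncate at $|l|\le L^C$ for large $C$. Each resulting integral is $O(T^d\prod_x\langle T(\Omega_x-\beta_x)\rangle^{-2})$, with $\beta$ independent of $\mathbf k$. The sums over $l$ cost only logarithms.
\end{proof}

\section{The reference spectrum}\label{sec-ref}
For $\sigma<1$, let $\mathcal X$ be the space of real functions on $\R$, smooth away from $0$, for which every $\langle k\rangle^a(k\partial_k)^j\phi$ is bounded. We fix $k_4$ and write
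\[
\nabla=(\partial_{k_1},\partial_{k_3}),\qquad m=\min_{j\le3}|k_j|,\qquad Y=(Y_1,Y_3)=\W[\phi]\,\frac{\nabla\Omega}{|\nabla\Omega|^2}.
\]

\begin{lemma}\label{lem-W}
Let $\phi=n_0$ if $\sigma>1$, and $\phi\in\mathcal X$ if $\sigma<1$. For every partition $\{i,j\}\cup\{i',j'\}$ of the four legs,
\begin{equation}\label{W1}
|\W|\la\min(1,\Delta_{ij})+\min(1,\Delta_{i'j'}).
\end{equation}
If $\sigma>1$, then $|\W|\la|\Omega|$. If $\sigma<1$, then $Y$ is locally Lipschitz on $\{m>0\}$, and
\begin{equation}\label{Y}
|Y|\lesssim m^{1-\sigma},\qquad|\nabla Y|\lesssim m^{-\sigma},\qquad|Y|\lesssim\frac{\min(|p|,|q|)}{\min_{j\le4}|k_j|}.
\end{equation}
Each bound in \eqref{Y} holds with an additional factor that decays rapidly in $\max_j|k_j|$.
\end{lemma}
\begin{proof}
The function $\W$ vanishes when $pq=0$. If $\sigma>1$, this gives $|\W|\lesssim\min(1,|p|,|q|,|pq|)$. Since $|k_1-k_3|+|k_2-k_4|\ge|q|$, we get \eqref{W1}. Also $\Omega=-pq\iint_{[0,1]^2}\omega''(k_2+sp+s'q)\,ds\,ds'$, so $|pq|\la|\Omega|$.

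Let $\sigma<1$ and put $d_{ij}=|k_i-k_j|/(|k_i|+|k_j|)$, with $0/0=0$. Then $|\phi_i-\phi_j|\lesssim d_{ij}\la\min(1,\Delta_{ij})$. By \eqref{W} and symmetry,
\begin{equation}\label{Wd}
|\W|\lesssim\min(d_{12}+d_{34},\,d_{14}+d_{23}).
\end{equation}
If $d_{13}+d_{24}$ is small, all four wave numbers are within relative distance $d_{13}+d_{24}$ of their mean. Hence also $|\W|\lesssim d_{13}+d_{24}$, which proves \eqref{W1}.

Put $d=\min(1,(|p|+|q|)/m)$. We claim that
\[
|\W|\lesssim d^2,\qquad|\nabla\W|\lesssim d/m,\qquad|\nabla\Omega|\gtrsim d\,m^{\sigma-1},\qquad|\nabla^2\Omega|\lesssim m^{\sigma-2}.
\]
The first two bounds are immediate unless $|p|+|q|\le m/4$. In that region they follow from the vanishing on $pq=0$ and from $|\nabla^2\W|\lesssim m^{-2}$. For the third, note that $|\nabla\Omega|\sim\max_{i,j\le3}\Delta_{ij}$, and choose $i,j$ with $|k_i|=m$ and $|k_j-k_i|\ge(|p|+|q|)/4$. The fourth is immediate.

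It follows that $|Y|\lesssim d\,m^{1-\sigma}$ and $|\nabla Y|\lesssim m^{-\sigma}$. The last bound in \eqref{Y} follows from $|\W|\lesssim|pq|/m^2$ if $d\le1/4$, and from \eqref{Wd} otherwise. The decay comes from the three factors $\phi$ in each term of $\W$.
\end{proof}

For $\sigma<1$, put $X_S=\prod_{j\le3}(1-\varphi(Sk_j))$ and $\widehat\varphi(z)=\int\varphi(\tau)e^{-i\tau z}d\tau$, and define
\[
\K_S(\phi)(k_4)=\int_{\R^2}S\widehat\varphi(S\Omega)\,X_S\,\W[\phi]\,dk_1dk_3 .
\]

\begin{definition}\label{def-ref}
If $\sigma>1$, the \emph{reference spectrum} is $n(t,k)=n_0(k)$. If $\sigma<1$, it is the formal solution $n=\sum_l(2\alpha^2t)^l\nu^S_l(k)$ of $\partial_tn=2\alpha^2\K_S(n)$ with $n(0)=n_0$.
\end{definition}

\begin{lemma}\label{lem-KS}
Let $\sigma<1$. The cubic maps $\K_S$ and $\K$ are bounded on $\mathcal X$, uniformly in $S$. For the truncated datum, $|\nu_l^S-\nu_l|\la S^{\sigma-1}\langle k\rangle^{-2}$.
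\end{lemma}
\begin{proof}
On each coordinate line, $\Omega$ has $O(1)$ intervals of monotonicity. Hence
\begin{equation}\label{coarea}
\int S\langle S\Omega\rangle^{-2}|\nabla\Omega|\langle k_1\rangle^{-2}\langle k_3\rangle^{-2}\,dk_1dk_3\lesssim1 .
\end{equation}
Since $|\W|=|Y||\nabla\Omega|$, this bounds $\langle k_4\rangle^a\K_S(\phi)$. Applying $k_4\partial_{k_4}$ to the integral amounts to applying $2+\sum_jk_j\partial_{k_j}$ to the integrand. By the homogeneity of $\Omega$, this produces integrals of the same form. So $\K_S$ is uniformly bounded on $\mathcal X$.

By \eqref{coarea} and $|Y|\lesssim d\,m^{1-\sigma}$, small neighborhoods of $\{m=0\}$ and of $p=q=0$ contribute uniformly little. Elsewhere we use the coarea formula and $\int\widehat\varphi=2\pi$. This gives $\K_S(\phi)\to\K(\phi)$ pointwise, so $\K$ is bounded on $\mathcal X$ as well.

Next, $S\widehat\varphi(S\Omega)-2S\widehat\varphi(2S\Omega)=\partial_\Omega[\psi(S\Omega)]$ for a Schwartz function $\psi$. Therefore
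\[
\K_S(\phi)-\K_{2S}(\phi)=-\int\psi(S\Omega)\operatorname{div}(X_SY)+\int2S\widehat\varphi(2S\Omega)(X_S-X_{2S})\W .
\]
In the first integral $|\operatorname{div}(X_SY)|\lesssim S^\sigma$, and the proof of Lemma \ref{lem-vc}(c) gives $O(S^{\sigma-1}\log S)$. In the second $|Y|\lesssim S^{\sigma-1}$, and \eqref{coarea} applies. Summing dyadically, we find $|\K_S(\phi)-\K(\phi)|\lesssim S^{\sigma-1}(\log S)\langle k_4\rangle^{-a}$ for every $a$.

The same three-vector bound shows that the trilinear form of $\K_S$ has norm $O(\log S)$ in the scale of polynomially weighted supremum norms. Since $n_0-\nin$ is negligible in these norms, the last assertion follows by induction on $l$.
\end{proof}

For admissible data, each $\nu_l^S$ is supported in $|k|\la1$ and has seminorms $\la1$. By polarization, each term of $\W[n(t)]$ is a power of $\alpha^2t$ times a linear combination of functions $\W[\phi]$ covered by Lemma \ref{lem-W}. For all $\sigma$, define
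\begin{equation}\label{B}
B(t,k_4)=\frac{4\alpha^2}{L^2}\sum_{k_1,k_3}\int_0^t\cos(\tau\Omega)\W[n(t-\tau)]\,d\tau,\qquad R(t)=\int_0^t(B-\partial_sn)(s)\,ds .
\end{equation}

\begin{lemma}\label{lem-R}
On $[0,T]$ we have $\|R^{(r)}(\cdot,k)\|_{BV}\la\lambda^r\rho(k)$, where $\rho$ is supported in $|k|\la1$ and $\|\rho\|_1\la1/S$. Moreover $\rho\le1/S$ if $\sigma>1$, and $\rho\le S^{\sigma-1}$ if $\sigma<1$.
\end{lemma}
\begin{proof}
Let $\sigma>1$. Then $\partial_tR=4\alpha^2L^{-2}\sum_{pq\ne0}(\W/\Omega)\sin(t\Omega)$. Expand $\int\varphi(t/T)|\partial_tR|^2dt$ and use Lemmas \ref{lem-W} and \ref{lem-vc}(c). This gives
\[
\int_0^T|\partial_tR|^2dt\la\alpha^4TL^{-4}\sum_\pm\sum_{pq\ne0}\sum_{p'q'\ne0}\langle T(\Omega\pm\Omega')\rangle^{-2}\la\alpha^4.
\]
By Cauchy--Schwarz, $\|R\|_{BV}\la\alpha^2S=\lambda^2/S$.

Let $\sigma<1$. We estimate the time average of $|\partial_tR^{(r)}|$, omitting the factor $\alpha^2\lambda^{r-2}$. Put $\Lambda=\min(T,|\Omega|^{-1})$, so that $|\int_0^tf(\tau)e^{i\tau\Omega}d\tau|\lesssim\|f\|_{BV}\Lambda$. By Lemma \ref{lem-vc}(c), the volume with weight $\Lambda$ is $\la1$ when any one wave number is fixed.

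\emph{Low frequencies.} Insert $1-X_S$ in $B$, so that some $|k_j|\le2/S$. Fixing this $k_j$ first gives $\la1/S$ in $\|\cdot\|_1$. On this set $|\W|\la\min(1,S^{\sigma-1}(\Delta_{12}+\Delta_{23}))$. So Lemma \ref{lem-vc}(a) gives $\la S^{\sigma-1}+T/L\lesssim S^{\sigma-1}$ for each $k_4$.

With the factor $X_S$, derivatives of order $l$ of the summand are $\la(TS^{1-\sigma})^l$. By \eqref{poisson} and Poisson summation, we may replace the sum by an integral with negligible error.

\emph{Large $\tau$.} Insert $1-\varphi(\tau/S)$ and use $\W\cos(\tau\Omega)=\tau^{-1}Y\cdot\nabla\sin(\tau\Omega)$. After integrating by parts we obtain
\[
\la S^{-1}\int_{m\ge1/S}m^{-\sigma}\Lambda\,dk_1dk_3,
\]
where all wave numbers are $\la1$. This is $\la S^{\sigma-1}$ for each $k_4$. It is $\la1/S$ in $\|\cdot\|_1$, as we see by fixing the smallest of $k_1,k_2,k_3$ first.

\emph{Small $\tau$.} For $t\ge2S$, the part of $B$ with $X_S\varphi(\tau/S)$ differs from $\partial_tn$ only in having $n(t-\tau)$ in place of $n(t)$. The difference of the amplitudes has $BV$ norm $\la S/T$ in $\tau$, so it contributes $\la1/S$. For $t\le2S$ both terms are $\la1$, and these times form a fraction $2/S$ of $[0,T]$.
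\end{proof}

\section{Stage 1: Wick ordering}\label{sec-wick}
All identities in this section are between formal series in $\alpha$. For a quartet, put $(z_1,z_2,z_3,z_4)=(a_{k_1},\overline{a_{k_2}},a_{k_3},\overline{a_{k_4}})$ and $D_j=\partial/\partial\overline{z_j}$. The vector field of \eqref{eq-a} is
\[
\mathcal L_t=\frac{i\alpha}{2L}\sum_{\text{quartets}}\e\,e^{-it\Omega}\sum_{j=1}^4(-1)^j\Big(\prod_{i\ne j}z_i\Big)D_j .
\]
Write $\mathcal D[f]=\sum_kf(k)\partial_{a_k}\partial_{\overline{a_k}}$ and $\mathcal D_t=\mathcal D[n(t)]$. The Wick ordering of a polynomial $P$ is $e^{-\mathcal D_t}P$. It satisfies
\[
\frac d{dt}(e^{-\mathcal D_t}P)(a(t))=(e^{-\mathcal D_t}\mathcal G_tP)(a(t)),\qquad\mathcal G_t=e^{\mathcal D_t}\mathcal L_te^{-\mathcal D_t}-\mathcal D[\partial_tn].
\]
Iterating gives
\begin{equation}\label{dyson}
(e^{-\mathcal D_t}P)(a(t))=\sum_{l\ge0}\int_{0<t_l<\dots<t_1<t}(e^{-\mathcal D_0}\mathcal G_{t_l}\cdots\mathcal G_{t_1}P)(a(0))\,d\mathbf t .
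\end{equation}
Conjugation by $e^{\mathcal D_t}$ replaces $z_i$ by $z_i+n_iD_i$, where $n_i=n(t,k_i)$. Moving derivatives to the right, we find
\begin{equation}\label{G}
\begin{split}
\mathcal G_t={}&\frac{i\alpha}{2L}\sum_{\text{quartets}}\e\,e^{-it\Omega}\sum_{\emptyset\ne O\subset\{1,2,3,4\}}\W_O\prod_{i\notin O}z_i\prod_{j\in O}D_j\\
&-\frac{2i\alpha}L\sum_kn(t,k)\big(a_k\partial_{a_k}-\overline{a_k}\partial_{\overline{a_k}}\big)-\mathcal D[\partial_tn],
\end{split}
\end{equation}
where $\W_O=\sum_{j\in O}(-1)^j\prod_{i\in O\setminus\{j\}}n_i$. The cancellations that we need are contained in
\begin{equation}\label{cancel}
\W_{\{1,2\}}=n_1-n_2,\qquad\W_{\{3,4\}}=n_3-n_4,\qquad\W_{\{1,2,3,4\}}=\W[n].
\end{equation}

\subsection{Molecules}
We represent the first term of \eqref{G} by an atom $x$ with a time $t_x$. Its legs in $O$ are \emph{outgoing}, and the others are \emph{incoming}. Every atom has an outgoing leg. An atom with four outgoing legs is a \emph{source}. The second term is a \emph{bead}, with one incoming and one outgoing leg. The third is a \emph{counterterm}, with two outgoing legs.

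In \eqref{dyson}, each derivative acts on a variable created at a later time. We record this by a \emph{forward bond} from an outgoing leg to an incoming one. After summing over the time orderings of a given graph, all times range over $[0,t]$, and a forward bond from $x$ to $y$ carries the factor $\one_{t_x<t_y}$. The variables of $P$ are the incoming legs of a \emph{root} at time $t$.

For Proposition \ref{prop-l1} we take $P=|a_k|^2$, so that the left side of \eqref{dyson} is $|a_k(t)|^2-n(t,k)$. This is the \emph{one-sided} case. For Proposition \ref{prop-main} we multiply the expansions of $a_k$ and $\overline{a_k}$, and join them at a common root with two legs. This is the \emph{two-sided} case.

Now take expectations with the moment--cumulant formula. The operators $e^{-\mathcal D_0}$ remove all pairings within one side. The unused incoming legs are therefore grouped into
\begin{itemize}
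\item \emph{cross bonds}, which join the two sides and carry $n_0(k)$;
\item \emph{blocks} of $l\ge2$ odd and $l$ even legs, which have a common wave number and carry a bounded cumulant.
\end{itemize}
Blocks do not occur for Gaussian data.

\subsection{Cancellation of bare collisions}
A \emph{bare collision} is a source $v$ together with an atom $w$ that receives three bonds from $v$. The fourth leg of $w$ is outgoing. Let $x$ be the endpoint of the fourth bond of $v$. Distinct bare collisions are disjoint and nonadjacent. For each of them, separate the regions $t_w<t_x$ and $t_x<t_w$.

In the first region $t_v$ ranges freely over $(0,t_w)$, and the pair acts at time $t_w$ as the operator $\mathcal D[B]$, with $B$ as in \eqref{B}. Indeed, there are four ways to contract a source with the monomial in \eqref{eq-a}. In each of them the source has resonance factor $-\Omega$ and coefficient $-\W$. Since $\e^2\W=\W$, this gives
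\[
2\alpha^2L^{-2}\,\W[n(t_v)]\,e^{-i(t_w-t_v)\Omega},
\]
and the conjugate equation gives the complex conjugate.

We combine these terms with the counterterms to obtain $\mathcal D[\partial_tR]$, and integrate in its time. The result is a \emph{defect bond}. It joins two incoming legs, at $x$ and $y$ say, and carries $R(\min(t_x,t_y),k)$. This procedure creates no new bare collision. Thus no counterterms remain, and
\begin{equation}\label{overlap}
\text{every remaining bare collision carries the factor }\one_{t_x<t_w}.
\end{equation}

We call the resulting graphs \emph{molecules}. They are connected, and there are $O(1)$ of them at each order. All their wave numbers are $\la1$. This follows by induction in time, because in each monomial of $\W_O$ all outgoing legs but one carry a factor $n$. From now on we fix a molecule, one term in each of its series $n$ and $R$, and a symbol from \eqref{symbols} at each atom. In doing so we keep the differences in \eqref{cancel} intact. Let $r$ be the total order in $\alpha$.

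\subsection{Marks, small bonds and twins}
A half of a soft atom is a \emph{sink} if both its legs are incoming, and a \emph{source half} if both are outgoing. We mark at most one half of each soft atom, as follows.
\begin{itemize}
\item If there is a sink, mark it. There cannot be two.
\item If there is no sink and exactly one source half, mark that half.
\item If there are two source halves, separate the two terms of \eqref{W}. In each term, mark the half that does not carry the difference.
\end{itemize}

A bond is \emph{small} if it carries a factor whose $BV$ norm, apart from its power of $\lambda$, is bounded by a function $\rho(k)\la1$ with $\|\rho\|_1\la1/S$. For $\sigma>1$ we require $\rho\la1/S$. Defect bonds are small by Lemma \ref{lem-R}. By \eqref{cancel}, an unmarked source half carries a factor $n(k)-n(k+q)$ with $|q|\le2/S$. This is $\la\min(1,(S|k|)^{-1})$ for $\sigma<1$, and $\lesssim1/S$ for $\sigma>1$. Hence
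\begin{equation}\label{small}
\text{every unmarked source half has a small bond.}
\end{equation}

Finally, we replace blocks by bonds. Split all soft atoms, regard blocks as vertices, and orient bonds from odd to even legs. Each component has a directed Euler circuit. Pair the legs of each block as this circuit does. The component stays connected. We call the new bonds \emph{twin bonds}. Each has a twin in the same component with the same wave number. We ignore these coincidences except in Case 2 of Section \ref{sec-stage2}.

\section{Reduction to Stage 2}\label{sec-red}
Suppose the molecule has $h$ atoms. With $k$ fixed, it has $h$ free wave numbers. After time integration each atom contributes $\alpha T/L=\lambda S/L$, and each bead contributes $\alpha T/L\le\lambda$. By Lemma \ref{lem-time}, the amplitude is $\la\lambda^r$ times the size, weighted by the bounds on the coefficients. In the one-sided case we also sum over $k$ against $L^{-1}\psi(k)$, where $|\psi|\le1$ is arbitrary.

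\subsection{Clusters}
For $1\le j\le J+1$, the \emph{$j$-clusters} are the components obtained by splitting all atoms of level at least $j$. They increase with $j$. The \emph{marks} of a $j$-cluster are its marked halves of level at least $j$. In addition, the root counts as one mark in the one-sided case and as two marks in the two-sided case.

Every cluster has a mark, because a path that follows outgoing legs ends at a sink or at the root. A $j$-cluster is \emph{deficient} if it has exactly one mark. It is \emph{minimal} if, in addition, it contains no deficient $j'$-cluster with $j'<j$. The minimal deficient clusters are disjoint. Call them $\C_1,\dots,\C_I$, with levels $j_1,\dots,j_I$.

Choose one $1$-cluster in each $\C_i$ and call it an \emph{anchor}. In the two-sided case the $1$-cluster of the root is a further anchor. In the one-sided case the whole molecule is deficient, so $I\ge1$.

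Consider the graph whose vertices are the $1$-clusters and whose edges are the soft atoms. Go through the edges in order of increasing level. Put an edge in $\T$ if it joins two different components of the edges already in $\T$. Put it also in $\F$, unless both components contain an anchor. Then $\T$ is a spanning tree, and each component of the forest $\F$ has exactly one anchor. The edges of $\T$ of level less than $j_i$ in $\C_i$ connect $\C_i$ and belong to $\F$.

Split all soft atoms outside $\T$, and those of $\T$ that are not interior to some $\C_i$. Here interior means lying in $\C_i$ and having level less than $j_i$. Then $\C_i$ becomes a connected graph $G_i$. Once the transfers of the split atoms are fixed, $G_i$ is a counting graph, in which halves act as shifts.

\begin{proposition}[Gain on deficient clusters]\label{prop-gain}
Let $\C=\C_i$, $G=G_i$ and $j=j_i$. By operations on the wave numbers of $G$ and the times of its unsplit atoms, the amplitude becomes a superposition of total mass $\la1$ of expressions as in Lemma \ref{lem-time}, up to a negligible error. In each of them, one of the following holds.
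\begin{enumerate}[(A)]
\item The weighted size of $G$ is $\la H(G)/S_*$.
\item There is a split atom $e$ of $\C$ with $j(e)<j$ such that the graph $G_e$, obtained by restoring $e$, has weighted size $\la H(G)/S_*$.
\end{enumerate}
The weight includes a factor $1/T$ if a time variable has been eliminated. Outside $G$, the only change is that one constraint, at a split atom $x$, may now concern $\Omega_x+\Omega_y$ for an atom $y$ of $G$. If $\sigma<1$, the wave numbers of $G$ may range over translates of $\Z_L$. If $\sigma>1$, the bounds hold with a suitable bond fixed.
\end{proposition}

\begin{proof}[Proof of Propositions \ref{prop-main} and \ref{prop-l1} assuming Proposition \ref{prop-gain}]
When the times and transfers of the split atoms are fixed, the integrand is a finite sum of products in which no factor involves two different $G_i$. So we may apply Proposition \ref{prop-gain} to all $G_i$ in turn, and then apply Lemma \ref{lem-time}.

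First fix the transfers of the soft atoms $x\notin\T$, except the restored ones. Including its factor $S$, each costs $\lesssim2^{-j(x)}$. The transfers of the split atoms in $\T$ are then determined by summing quartet relations.

Suppose $T\le L$, so that $S_*=S$. Count the $G_i$ by Proposition \ref{prop-gain}. In case (B) the factor $2^{-j(e)}$ is missing, which costs at most $2^{j_i-1}$. In the two-sided case, count the $1$-cluster of the root by Proposition \ref{prop-count}(a).

Now move along $\F$ away from the anchors. At an edge $x$, one half is known. Two-vector counting determines the other half at a cost $\la S\cdot2^{j(x)}/S$. Any extra terms $\Omega_y$ in the constraint of $x$ are already known. The next $1$-cluster then has a fixed bond, so its size is $\la1$. We do not use the constraints of the atoms in $\T\setminus\F$, so each of them costs $S$. The total size is
\begin{equation}\label{total}
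\la S_*^{|\T\setminus\F|-I}\prod_{x\notin\T}2^{-j(x)}\prod_{x\in\F}2^{j(x)}\prod_{i=1}^I2^{j_i-1}.
\end{equation}

Suppose $T>L$. Then $\sigma=2$ and we are in the two-sided case. All symbols and constraints inside $G_i$ are invariant under a common translation of its wave numbers. Proposition \ref{prop-gain} thus bounds the decorations of $G_i$ modulo translation, and these determine each $\Omega_y$. We determine the translations, and the other clusters, by moving along all of $\T$ away from the root. An atom of $\T\setminus\F$ now costs $2^{j(x)}\lesssim L/S=S_*$. So \eqref{total} holds again.

Let $s_j$ be the number of atoms of level at least $j$. Let $c_j+1$ be the number of $j$-clusters, $f_j$ the number of those without an anchor, and $m_j=\#\{i:j_i>j\}$. By construction, $\T$ has $c_j$ edges of level at least $j$, and $\F$ has $f_j$. The power of $2$ in \eqref{total} is therefore
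\begin{equation}\label{exponent}
\sum_{j=1}^J(c_j+f_j+m_j-s_j).
\end{equation}

We claim that no term is positive. A $j$-cluster without an anchor is not deficient, since every deficient cluster contains a minimal one. If $j_i>j$, the $j$-cluster containing the anchor of $\C_i$ is not deficient, by minimality. These $f_j+m_j$ clusters are distinct, and each has at least two marks. Every soft atom provides at most one mark. In the two-sided case, counting marks outside the cluster of the root gives $s_j\ge c_j+f_j+m_j$. In the one-sided case, counting all marks gives $s_j+1\ge(c_j+1)+f_j+m_j$. This proves the claim.

Finally, $|\T\setminus\F|$ is the number of anchors minus one. It equals $I$ in the two-sided case and $I-1$ in the one-sided case. So \eqref{total} is $\la1$ in the first case and $\la1/S$ in the second.
\end{proof}

\section{Stage 2: Proof of Proposition \ref{prop-gain}}\label{sec-stage2}
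The only mark of $\C$ is a sink or the one-sided root. Call it $\mathfrak s$. Every forward path in $\C$ can be continued to $\mathfrak s$. In particular $\C$ has no cross bond, because forward paths from its two ends would stay on different sides. By a \emph{point} we mean an atom, a half, a bead or the root. The \emph{atoms of $G$} are its unsplit atoms. Each soft atom of $G$ belongs to $\T$, so splitting it disconnects $G$, and its transfer is determined.

\subsection{The four cases}
\emph{Case 1: $\C$ has a small bond.} Fix that bond, apply Proposition \ref{prop-count}(a), and sum against $\rho$. This gives (A).

\emph{Case 2: $\C$ has a twin bond.} Cut this bond and its twin. Neither is a forward bond, so $\C$ stays connected through $\mathfrak s$. If $G$ stays connected, Proposition \ref{prop-count}(d) gives (A). Otherwise $G$ falls into two components, and some split atom $e$ with $j(e)<j$ has a half in each. Proposition \ref{prop-count}(d) for $G_e$ gives (B).

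In the remaining cases all bonds of $\C$ are forward bonds. By \eqref{small}, $\C$ contains no soft source and no source half of level at least $j$. So every backward path ends at a hard source. Such a source carries $\W[n]$, and thus satisfies \eqref{W1}.

\emph{Case 3: some source has a figure eight in $G$, or in some $G_e$ with $j(e)<j$.} Apply \eqref{W1} to the partition of its legs given by the two cycles. Proposition \ref{prop-count}(c), applied to each of the two terms, gives (A) or (B).

\emph{Case 4: none of the above.} This case occupies the rest of the section.

\begin{lemma}\label{lem-structure}
In Case 4 there are a source $v$ and a hard atom $w$ with the following properties.
\begin{enumerate}[(a)]
\item The space $G\setminus\{v,w\}$ has four components, called \emph{lines}. Each is attached to one leg of $v$ and one leg of $w$.
\item The three \emph{inner} lines, those not containing $\mathfrak s$, contain no source. All their points $y$ satisfy $t_v<t_y<t_w$.
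\item Some neighbor $x$ of $v$, lying on a line, satisfies $t_v<t_x<t_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take any source $v$ and detach its four legs from one another. Since there is no figure eight, no two disjoint paths pair these four ends. Each component contains an even number of ends, so all four lie in one component. A minimal tree joining them must be a star with a center $w$ of degree four, because any other tree contains two such paths. A path joining two arms of the star and avoiding $w$ would also produce two such paths. This proves (a). Since $G\setminus\{w\}$ is connected, $w$ is hard.

No split atom $e$ with $j(e)<j$ has halves on two different lines. Otherwise these two lines would give a cycle through $v$ and $e$ in $G_e$, and the other two a cycle through $v$ and $w$. So the lines remain separated in $\C$. A forward path from an inner line to $\mathfrak s$ cannot enter $v$, so it passes through $w$. Thus inner points precede $w$, and the bond between an inner line and $w$ points into $w$.

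Choose $v$ with the fewest inner points. Suppose an inner line $\ell$ contains a source $v'$, with partner $w'$. These two atoms are joined by four bond-disjoint paths, while $\ell$ is attached by two bonds. Hence $w'\in\ell$. The connected set $G\setminus\ell$ contains $\mathfrak s$, so the inner lines of $v'$ lie in $\ell\setminus\{v'\}$. This contradicts the choice of $v$. Therefore backward paths from inner points end at $v$, which proves (b).

If some inner line contains a point, its first point satisfies (c). Otherwise $v,w$ is a bare collision, and (c) follows from \eqref{overlap}.
\end{proof}

We say that an atom $y$ of $G$ is \emph{glued} if $t_y$ has been eliminated in one of two ways. Either $t_y=0$, or $t_y=t_x-\vartheta$ for a constant $\vartheta$. In the second case $x$ must be a half, a bead, or an atom of $G$ that is separated from $y$ by cutting two bonds.

\begin{lemma}\label{lem-glue}
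If an atom is glued, the weighted size of $G$ with any one bond fixed is $\la H(G)/S$.
\end{lemma}
\begin{proof}
We gain a factor $1/T$ and lose the constraint at $y$. If $x$ is present, its constraint now concerns $\Omega_x+\Omega_y$. Unless $x$ is an atom of $G$, Proposition \ref{prop-count}(b) gives $SH(G)/T$.

If $x$ is an atom of $G$, cut the two bonds. Their wave numbers differ by a known shift, so each side closes up to a counting graph. First count the side containing the fixed bond, using Proposition \ref{prop-count}(b) to drop the constraint at whichever of $x,y$ it contains. The joint constraint is now an ordinary constraint on the other atom. Count the second side by Proposition \ref{prop-count}(a). We again obtain $SH(G)/T$.
\end{proof}

\subsection{Case 4 for $\sigma>1$}
Here $n=n_0$. The variable $t_v$ occurs only in $e^{-it_v\Omega_v}$ and in the condition that $v$ precede its neighbors. Separate cases according to the earliest neighbor $x$. By Lemma \ref{lem-structure}(c), it is neither $w$ nor the root, and it lies on a line. Then
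\[
\int_0^{t_x}\W_v\,e^{-it_v\Omega_v}dt_v=\frac{i\W_v}{\Omega_v}\big(e^{-it_x\Omega_v}-1\big),
\]
and $|\W_v/\Omega_v|\la1$ by Lemma \ref{lem-W}. In both terms $v$ is glued, so Lemma \ref{lem-glue} gives (A).

\subsection{Case 4 for $\sigma<1$}\label{sec-scaling}
Label the legs of $v$ so that the inner lines are attached at $a=1,2,3$. The symmetries of a quartet change $\Omega$ and $\W$ at most by a sign. We may assume that the coefficient at $v$ is $\W_v=\W[\phi]$ times a power of $t_v/T$.

\emph{Step 1: passage to an integral.} Write the wave number on a bond $b$ of $G$ as $k_b=\xi_b+\delta_b$. Here $\xi$ satisfies the linear relations of $G$ with all shifts equal to zero, and $\delta_b=O(1/S)$ is a fixed solution of the relations with shifts. Since $G\setminus\{v\}$ is connected, we can take $\delta=0$ on the legs of $v$.

Insert $\prod_b(1-\varphi(Sk_b/C_0))$ for a large constant $C_0$. The complementary term is bounded by a sum of terms with a small bond, and is treated as in Case 1. We now have
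\[
\mu:=\min_b|k_b|\ge C_0/S,\qquad|\xi_b|\sim|k_b|.
\]
Consider the variables $k_1,k_3$ at $v$ and the loop variables of the inner lines. No soft transfer depends on them, nor does any wave number on the fourth line. The summand is smooth in these variables, with derivatives of order $l$ that are $\la(TS^{1-\sigma})^l$. By \eqref{poisson} and Poisson summation, we may replace their sum by an integral.

Put $\tau=t_w-t_v$ and $s_y=t_y-t_v$. Up to a negligible error and a logarithmic number of terms, we may restrict to $\tau_0\le\tau<2\tau_0$ for some $\tau_0$.

\emph{Step 2: the vector field.} Let $Y$ be the field of Lemma \ref{lem-W} at $v$. Put $Y_2=Y_1+Y_3$ and $c_a=Y_a/k_a$, so that $|c_a|\la\mu^{-\sigma}$. Define a vector field $Z$ by
\[
Z\xi_b=c_a\xi_b,\qquad Zt_y=-\sigma c_as_y
\]
for the bonds $b$ and the atoms $y$ of $G$ on the inner line $a$. All other variables are fixed, including the times of halves and beads. The field is tangent to the linear relations, and $Z\tau=0$. Each $c_a$ depends only on the quartet at $v$. So $\operatorname{div}Z$ is $\operatorname{div}Y$ plus a linear combination of the $c_a$, and is $\la\mu^{-\sigma}$.

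Let $\Phi=\sum_yt_y\Omega_y$ be the total phase. The terms of $\Phi$ involving the bonds of line $a$ add up to
\[
\sum_ys_y\Omega_y+(-1)^a\tau\,\omega(k_a').
\]
Here $y$ runs over the atoms and halves on the line, $\Omega_y$ for a half is its part of the resonance factor, and $k_a'=k_a+O(1/S)$ is the wave number at $w$. By the homogeneity of $\omega$,
\[
\big|Z\omega(k_b)-\sigma c_a\omega(k_b)\big|=|c_a\delta_b\,\omega'(k_b)|\la(S\mu)^{-1}.
\]
For an atom $y$, the main term in $Z(s_y\Omega_y)$ is cancelled by $Zt_y$. For a half, the main term is already small, since $|\Omega_y|\lesssim S^{-1}\mu^{\sigma-1}$. Similarly, $Z\omega(k'_a)$ differs from $Y_a\omega'(k_a)$ by $\la(S\mu)^{-1}$. Since $Y\cdot\nabla\Omega_v=\W_v$, we obtain
\begin{equation}\label{ZPhi}
Z\Phi=-\tau(\W_v+E),\qquad E=\sum_y\frac{s_y}\tau E_y,\qquad|E_y|\la(S\mu)^{-1}.
\end{equation}
The sum is over the inner points and $w$, and the $E_y$ depend only on wave numbers.

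Let $F$ be the product of all other factors in the integrand. Integration by parts gives
\begin{equation}\label{IBP}
\int\W_vFe^{-i\Phi}=\int\Big(-EF+\frac i\tau\big(ZF+F\operatorname{div}Z\big)\Big)e^{-i\Phi},
\end{equation}
where $ZF$ is taken in the sense of distributions.

\emph{Step 3: the terms of \eqref{IBP}.} By Lemma \ref{lem-structure}(b), $0\le s_y\le\tau$. So $s_y/\tau=(s_y/\tau_0)(\tau_0/\tau)$ is a product of factors of bounded $BV$ norm. A weight $\mu^{-1}$ is harmless in any bound that holds with an arbitrary bond fixed. Indeed, $\mu^{-1}\le\sum_b|k_b|^{-1}$, and we fix $k_b$ first and sum over $1/S\le|k_b|\la1$. There are three kinds of terms.

(i) The term $EF$ has weight $(S\mu)^{-1}$. Proposition \ref{prop-count}(a) gives (A).

(ii) Suppose $Z$ acts on the indicator function of the time domain. The conditions \eqref{overlap} involve no time moved by $Z$, by Lemma \ref{lem-structure}(a) and (b). So we obtain faces $t_y=t_{y'}$, where $y$ is an inner atom and $y'$ is a neighbor. If $y'$ is $v$ or an atom of the same line, then $Z$ is tangent to the face and there is no contribution. Otherwise $y'$ is a half, a bead, or $w$. Then $y$ is glued, with the coefficient $\pm\sigma c_as_y/\tau$. Lemma \ref{lem-glue} gives (A).

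(iii) In all other terms, $Z$ acts on a smooth factor or we have $\operatorname{div}Z$. We claim that this costs $\la\mu^{-1}$. The factors from $n$, the cutoffs of Step 1, and the hard symbols on the inner lines cost $\la\max_a|c_a|$. Soft symbols are constant. The derivatives of the symbols at $v$ and $w$ are $O(S|Y|)$, and are supported where $\min(|p|,|q|)\lesssim1/S$ at $v$. The last bound in \eqref{Y} then proves the claim.

These terms also carry $1/\tau$. Take $x$ from Lemma \ref{lem-structure}(c) and substitute $t_v=t_x-\vartheta$, where $0<\vartheta<2\tau_0$. The measure $d\vartheta/\tau_0$ has bounded mass, and for each $\vartheta$ the atom $v$ is glued. Lemma \ref{lem-glue} gives (A).

In each case, before counting we write the integrals over wave numbers as averages of sums over translates of $\Z_L$. This completes the proof of Proposition \ref{prop-gain}. \qed

\section{The linearized operator}\label{sec-lin}
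Take the truncated datum, and put $\widehat{U_r}=e^{-it\omega}\J_r$ and $U=\sum_{r\le N}U_r$. The function $U$ has frequencies $O(K)$.

\begin{proposition}\label{prop-rem}
Suppose that $\alpha^2T\le L^{-\epsilon}$. Suppose also that $\E|\J_r(t,k)|^2\la L^{-\epsilon r}$ for $t\le T$, $r\le N$ and all admissible data. Then, outside an event of negligible probability, \eqref{gauged} with data \eqref{DAT} has a smooth solution on $[0,T]$, and $\|V-U\|_{H^1}\le L^{-100}$ there.
\end{proposition}
\begin{proof}
\emph{Step 1: random bounds.} Let $M_r(t)$ be the differential of $U_r(t)$ with respect to the initial datum. It is real-linear, and it sends a frequency $k$ to frequencies within $O(K)$ of $\pm k$. Let $P$ and $P'$ be the projections onto $|k|\le2K^2$ and $|k|\le K^2$.

Add $\eta\,\varphi(k/2K^2)g'_k$ to the datum, where $0\le\eta\le1$ and the $g'_k$ are new independent standard Gaussians. These data are admissible, and their iterates are polynomials in $\eta$ of bounded degree. So the assumed bound also holds for the derivative at $\eta=0$. This bounds the mean square of the Hilbert--Schmidt norm of $M_rP$ by $\la L^{1-\epsilon r}$. By translation invariance we also have $\E|U_r(t,x)|^2\la L^{-\epsilon r}$.

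We use hypercontractivity in the following form (see \cite[Section 9]{V}). For a polynomial $X$ of degree $d$ in $g_k,\overline{g_k}$ and $2\le s<\infty$, one has $\|X\|_{L^s}\le C_{s,d}\|X\|_{L^2}$. Apply it to $U_r$ and to the matrix entries of $M_rP$, on a grid in $(t,x)$ whose mesh is a large negative power of $L$. Between grid points use the trivial polynomial bounds on derivatives. Outside an event of negligible probability we get, for all $t\le T$,
\[
\|U_r\|_{L^\infty}\la L^{-\epsilon r/2},\qquad\|M_rP\|\le L^{1-\epsilon r/2},\qquad\|u_{\mathrm{in}}-U(0)\|_{H^1}\le L^{-1000}.
\]
Let $\mathcal A=-i\omega(D)+i\alpha\mathcal N'(U)$ and $\mathcal M=\sum_{r\le N}M_r$. By the choice of $N$, the function $U$ solves \eqref{gauged} up to an error of at most $L^{-1000}$ in $H^1$. Likewise $\|(\partial_t\mathcal M-\mathcal A\mathcal M)P\|\le L^{-1000}$.

\emph{Step 2: low frequencies.} Let $\partial_tb=\mathcal Ab+f$. Put $X=\sup_t\|b\|_{L^2}$ and $X_0=\|b(0)\|_{L^2}+\sup_t\|f\|_{L^2}$. Let $\dagger$ denote the adjoint for the symplectic form $\operatorname{Im}\langle\cdot,\cdot\rangle$. It preserves operator norms and fixes $P$. Since \eqref{gauged} is Hamiltonian, $\mathcal A^\dagger=-\mathcal A$. Hence
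\[
\partial_t(P\mathcal M^\dagger b)=\big((\partial_t\mathcal M-\mathcal A\mathcal M)P\big)^\dagger b+P\mathcal M^\dagger f.
\]
As $T\le L^2$, this gives $\|P\mathcal M^\dagger b\|_{L^2}\le L^4X_0+L^{-900}X$.

The formal linearized flow is symplectic, so $\sum_{r+r'=l}M_rM_{r'}^\dagger=\one_{l=0}\,\mathrm{Id}$. Also $P'M_r=P'M_rP$. Thus $\|P'\mathcal MP\mathcal M^\dagger-P'\|\le L^{-1000}$, and
\begin{equation}\label{low}
\|P'b\|_{L^2}\le L^6X_0+L^{-800}X.
\end{equation}

\emph{Step 3: high frequencies.} Let $b_1=(1-P')b$. We have
\[
\mathcal N'(U)b=2\Big(|U|^2-\fint|U|^2\Big)b+U^2\overline b-4U\fint\operatorname{Re}(\overline Ub).
\]
So $\partial_t\|b\|_{L^2}^2=2\alpha\operatorname{Re}\big(i\int U^2\overline{b_1}^2\big)$, up to terms $\la(\|P'b\|_{L^2}+X_0)X$. Define
\[
Q=\int_0^\infty\!\!\int_{\mathbb T_L}\big(e^{s\omega(D)}U\big)^2\,\overline{\big(e^{-s\omega(D)}b_1\big)}^{\,2}\,dx\,ds .
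\]
On functions with frequencies $O(K)$, the operator $\omega(D)$ has norm $O(K^\sigma)$ in $L^\infty$. This is because $|\xi|^\sigma\varphi(\xi)$ has an integrable Fourier transform. On the frequencies of $b_1$ we have $\omega\ge K^{2\sigma}$. So the integral converges, and $|Q|\la X^2$.

In $\partial_tQ$, the linear parts of the equations contribute exactly $i\int U^2\overline{b_1}^2$. The other terms are $\la\alpha X^2+X_0X$. Integrating the derivative of $\|b\|^2_{L^2}-2\alpha\operatorname{Re}Q$, we get
\[
X^2\la X_0^2+(\alpha+\alpha^2T)X^2+T\big(X_0+\sup_t\|P'b\|_{L^2}\big)X .
\]
For small $\theta$, this and \eqref{low} give $X\le L^{10}X_0$.

\emph{Step 4: conclusion.} The derivative $\partial_xb$ solves the same linear equation, with an additional forcing of norm $\la X$. So the estimate of Step 3 holds in $H^1$ with constant $L^{25}$. For $b=V-U$, the forcing has $H^1$ norm $\la L^{-1000}+\|b\|_{H^1}^2$ as long as $\|b\|_{H^1}\le1$. Local well-posedness in the algebra $H^1$, a continuity argument, and persistence of regularity finish the proof.
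\end{proof}

\section{Proof of the main theorems}
\subsection{The main range}
Let $T$ be as in Theorem \ref{thm-nls} or \eqref{T}, so that $\lambda^2\le L^{-\epsilon}$. By Proposition \ref{prop-main}, Proposition \ref{prop-rem} applies. Exceptional events contribute negligibly, by conservation of mass for $u$ and hypercontractivity for $U$. For $\sigma=2$ the solution is global almost surely. Fix $t\in[L^\epsilon,T]$. The $\J_r$ do not depend on $T$, so we may now apply all earlier estimates with $T=t$. Up to $O(L^{-50})$, both uniformly in $k$ and in $\|\cdot\|_1$,
\[
\E|\widehat u(t,k)|^2=\sum_{r\le N}\mathcal E_r,\qquad\mathcal E_r=\sum_{r_1+r_2=r}\E\,\J_{r_1}\overline{\J_{r_2}} .
\]
Here $\mathcal E_0=n_0$, which differs negligibly from $\nin$. The terms with $r\ge3$ are $\la\lambda^3$.

The polynomial $\mathcal L_s|a_k|^2$ contains only quartets with $pq\ne0$, so $\mathcal E_1=0$. For Gaussian data, the only contributions of order two in Section \ref{sec-wick} are the bare collision and the counterterm. Hence
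\[
\mathcal E_2=n^{(2)}+R^{(2)}.
\]

For general data, $\mathcal E_2=\int_{0<s<s'<t}\E\,\mathcal L_s\mathcal L_{s'}|a_k|^2$. By rotation invariance, a quartet in $\mathcal L_{s'}|a_k|^2$ contributes only together with its conjugate in $\mathcal L_s$. The contribution has its Gaussian value unless two wave numbers coincide, that is, unless $p=\pm q$. For uniform phases the correction is therefore
\[
\lesssim\alpha^2L^{-2}\sum_{p=\pm q\ne0,\ |q|\la1}\min(t,|\Omega|^{-1})^2.
\]
This is always $\la\lambda^2t/L$, and it is $\lesssim\lambda^2S/L$ for $\sigma=2$. In all our cases it is $\la\lambda^2L^{-\epsilon/2}$.

By Lemmas \ref{lem-KS} and \ref{lem-R}, $n^{(2)}+R^{(2)}$ differs from $\frac t{\Tk}\K(\nin)$ by $\la\lambda^2S^{-c}$. Here $c=1$ if $\sigma>1$, and $c=1-\sigma$ if $\sigma<1$. Since $S\ge L^{\epsilon/2}$, choosing $\theta$ small proves Theorem \ref{thm-nls}, and Theorem \ref{thm-mmt} in the range \eqref{T}.

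For Theorem \ref{thm-all}, take $N\ge2M+2$. By Proposition \ref{prop-l1} and $\mathcal E_1=0$, we may replace $\sum_r\mathcal E_r$ by $\sum_{2l\le N}(t/\Tk)^l\nu_l^S$, with an error $\la\lambda^2/S$ in $\|\cdot\|_1$. By Lemma \ref{lem-KS}, we may replace $\nu_l^S$ by $\nu_l$ with an error $\la\lambda^2S^{\sigma-1}$. The terms with $l>M$ are $O((t/\Tk)^{M+1})$. \qed

\subsection{The additional range for $\sigma<1$}
It remains to prove the last sentence of Theorem \ref{thm-mmt}. Let $L^\epsilon\le T\le L^{1-\epsilon}$. Condition \eqref{poisson} was used only in Lemma \ref{lem-R} and Section \ref{sec-scaling}. Define the reference spectrum with $\K_{S_0}$, where $S_0=L^{\epsilon/2}\le S$. Since $TS_0^{1-\sigma}\le L^{1-\epsilon/2}$, Lemmas \ref{lem-KS} and \ref{lem-R} hold with $S_0$ in place of $S$ in their bounds. So $\mathcal E_2$ has the same asymptotics as before, and defect bonds remain bounded.

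Consider a two-sided molecule of order $r\ge2$. Call a minimal deficient cluster \emph{bad} if it contains a defect bond or falls under Case 4. Suppose there are $I'$ bad clusters. Each contains a defect bond, which has order at least two, or two hard atoms. Hence $r\ge2I'+s_1$.

Repeat Section \ref{sec-red} without placing anchors in the bad clusters. The count of marks now shows that each term of \eqref{exponent} is at most $I'$. Each term is also at most $2c_j-s_j$. If $c_j\ge1$, every $j$-cluster has at least two halves of level at least $j$, because their transfers are nonzero and their signed sum vanishes. Then $s_j\ge c_j+1$, so $2c_j-s_j\le s_1-2$. Each term of \eqref{exponent} is therefore at most
\[
\max\big(0,\min(I',s_1-2)\big)\le\frac{r-2}3 .
\]
It follows that
\[
\big|\E\,\J_{r_1}\overline{\J_{r_2}}\big|\la\lambda^rS^{(r-2)/3}=\lambda^2(\alpha T^{2/3})^{r-2},\qquad r=r_1+r_2\ge2.
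\]
If $T\le L^{3\gamma/2-\epsilon}$, then $\alpha T^{2/3}\le L^{-2\epsilon/3}$. So Proposition \ref{prop-rem} applies, and \eqref{main} follows as above. \qed

\begin{thebibliography}{99}
\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani, J. Shatah, \emph{Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation}, Invent. Math. 225 (2021).
\bibitem{CG} C. Collot, P. Germain, \emph{On the derivation of the homogeneous kinetic wave equation}, Comm. Pure Appl. Math. 78 (2025).
\bibitem{DH1} Y. Deng, Z. Hani, \emph{On the derivation of the wave kinetic equation for NLS}, Forum Math. Pi 9 (2021).
\bibitem{DH2} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
\bibitem{DH3} Y. Deng, Z. Hani, \emph{Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.
\bibitem{DH4} Y. Deng, Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.
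\bibitem{DIP} Y. Deng, A. D. Ionescu, F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, arXiv:2504.14304.
\bibitem{DL} I. E. Dzyaloshinskii, A. I. Larkin, \emph{Correlation functions for a one-dimensional Fermi system with long-range interaction (Tomonaga model)}, Sov. Phys. JETP 38 (1974).
\bibitem{GN} G. Gallavotti, F. Nicol\`o, \emph{Renormalization theory in four-dimensional scalar fields I}, Comm. Math. Phys. 100 (1985).
\bibitem{Lu} H. L\"u, \emph{The wave kinetic theory for quasilinear MMT equation}, arXiv:2608.22710.
\bibitem{LM} J. Lukkarinen, M. Marcozzi, \emph{Wick polynomials and time-evolution of cumulants}, arXiv:1503.05851.
\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).
\bibitem{MMT} A. J. Majda, D. W. McLaughlin, E. G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. 7 (1997).
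\bibitem{V} K. D. Vassilev, \emph{One-dimensional wave kinetic theory}, arXiv:2408.13693.
\bibitem{VW} K. D. Vassilev, B. Wu, \emph{Rigorous derivation of the wave kinetic equation for full $\beta$-FPUT system}, arXiv:2605.19308.
\bibitem{Wu} B. Wu, \emph{Rigorous derivation of the wave kinetic equation for $\beta$-FPUT system}, arXiv:2506.02948.
\end{thebibliography}
\end{document}
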